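\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\sn}[1]{\langle #1\rangle}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SBO}{\mathrm{SBO}_{\beta,a}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}

\title{Exact formulas for the Stochastic Bessel Operator\\ and the $\Sine$ process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\beta>0$ we give explicit convergent series for the law of each eigenvalue of the Stochastic Bessel Operator, and for the law of the number of $\Sine$ points in an interval. The terms are indexed by an integer and a pair of partitions, and are built from finitely many gamma functions, sines and linear factors. For a set of parameters of Hausdorff dimension zero, which includes the rational $\beta$ in the bulk, each term must be replaced by a Cauchy integral. The formulas extend to general $\beta$ the instanton expansions of Gamayun, Iorgov and Lisovyy for the Bessel and sine kernel determinants.
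\end{abstract}

\section{Introduction}

We compute the distributions that govern the hard edge and the bulk of $\beta$-ensembles. Let $\beta>0$ and $a>-1$, and draw points $0<x_1<\dots<x_n$ from the density proportional to
\begin{equation}\label{laguerre}
\prod_{i<j}|x_i-x_j|^{\beta}\prod_{j=1}^n x_j^{\frac\beta2(a+1)-1}e^{-x_j}.
\end{equation}
Confirming a conjecture from \cite{ES}, Ram\'irez and Rider \cite{RR} proved that the points $\frac{2n}{\beta}x_j$ converge in finite dimensional distributions to the eigenvalues $\Lambda_1<\Lambda_2<\cdots$ of the Stochastic Bessel Operator
$$
\SBO=-\,e^{(a+1)x+\frac2{\sqrt\beta}b(x)}\frac{d}{dx}\,e^{-ax-\frac2{\sqrt\beta}b(x)}\frac{d}{dx}.
$$
Here $b$ is a Brownian motion, and the boundary condition at zero is Dirichlet. Rider and Waters \cite{RW} showed that this limit is universal: for $\beta\ge1$ it arises from every polynomial potential $V$ for which $V(x^2)$ is uniformly convex (see also \cite{Kw}). In the bulk the corresponding limit is the $\Sine$ process \cite{VV}, which we normalize to have unit density.

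These results identify the universal laws but do not evaluate them. To do so we need some notation. Throughout, $g=\beta/2$, $\sn{x}=\sin\pi x$, and $\alpha$ is a complex parameter with $\RE\alpha>0$. For $k\ge0$ put
$$
\Delta_k=k\alpha+gk(k-1),\qquad \nu_k=\alpha+g(2k-1),\qquad \rho_k=\tfrac{1-\alpha}{2}-gk .
$$
A partition $\lambda$ is identified with its set of boxes $(i,c)$, $1\le c\le\lambda_i$, and $\lambda'$ is its transpose. Let
$$
[x]_\lambda=\prod_{(i,c)\in\lambda}\bigl(x+c-1-g(i-1)\bigr),\qquad
H_\lambda=\prod_{x\in(g,1)}\ \prod_{(i,c)\in\lambda}\bigl(x+\lambda_i-c+g(\lambda'_c-i)\bigr),
$$
where the outer product in $H_\lambda$ has the two factors $x=g$ and $x=1$. For any $\lambda$, and any $\mu$ with at most $k$ rows, set $\nu=\nu_k$, $y_j=\nu-gj+\mu_j$ and
\begin{equation}\label{omega}
\begin{split}
\omega_k(\lambda,\mu)={}&\frac{[-gk]_\lambda}{H_\lambda\,[1-\alpha-gk]_\lambda}\cdot
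\frac{[gk]_\mu\,[\nu-gk]_\mu}{H_\mu\,[\nu]_\mu\,[\nu+1-g]_\mu}\\
&\times\prod_{j=1}^k\prod_{c=1}^{\lambda_1}
\frac{(y_j+g-c)(y_j+1-c)}{(y_j+g-c+g\lambda_c')(y_j+1-c+g\lambda'_c)} .
\end{split}
\end{equation}
Sums over $\lambda,\mu$ always run over such pairs. Next, define
$$
D_k=\prod_{j=0}^{k-1}\frac{\Gamma(1+gj)\,\Gamma(g+gj)}{\Gamma(1+\alpha+g(k-1+j))\,\Gamma(\alpha+g(k+j))},\qquad
\widehat D_k=D_k\prod_{j=0}^{k-1}\frac{\Gamma(\frac{1+\alpha}2+gj)^2}{2\pi},
$$
and, for $l+m+r=k$,
\begin{equation}\label{tau}
\tau(l,m,r)=(-1)^r\binom{k}{l,m,r}_{\!g}\,
\frac{\prod_{j=k-l}^{k-1}\sn{gj}\ \prod_{j=k-r}^{k-1}\sn{\alpha+gj}}{\prod_{j=m}^{k-1}\sn{\alpha+g(k-1+j)}} .
\end{equation}
The multinomial coefficient is formed with $\sn g\sn{2g}\cdots\sn{kg}$ in place of $k!$. It is a Laurent polynomial in $e^{\ii\pi g}$, bounded by $3^k$ for real $g$. The values $\tau(1,0,0)=0$, $\tau(0,0,1)=-1$, and $\omega_0(\lambda,\emptyset)=0$ for $\lambda\ne\emptyset$, are used for all $\alpha$.

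The denominators above can be small. For $K\ge2$ let $\mathcal A_K$ be the set of $\alpha$ such that
$$
\RE\alpha\ge K^{-1},\qquad |\alpha|\le K,\qquad \dist(\alpha+gr,\mathbb Z)\ge K^{-r}\quad\text{for } r=1,2,\dots,
$$
and call $\alpha$ \emph{admissible} if it lies in some $\mathcal A_K$. Every nonreal $\alpha$ is admissible. If a real $\alpha>0$ is not, then either $\alpha+gr\in\mathbb Z$ for some $r\ge1$, or $\dist(\alpha+gr,\mathbb Z)<2^{-r}$ infinitely often. Such $\alpha$ form a set of Hausdorff dimension zero. The same is true of the set of $\beta$ for which $\alpha=1$ is not admissible.

\begin{theorem}\label{thm:hard}
Let $\beta>0$, $\zeta>0$ and $m\ge0$. The series
\begin{equation}\label{H}
\mathcal H_m(\zeta;\alpha)=\sum_{k\ge m}\tau(0,m,k-m)\,D_k\,\zeta^{\Delta_k}\sum_{\lambda,\mu}\omega_k(\lambda,\mu)\,(-\zeta)^{|\lambda|+|\mu|}
\end{equation}
converges absolutely at every admissible $\alpha$, and its sum extends to a holomorphic function on $\RE\alpha>0$. For all $a>-1$ and $s>0$, with $\Lambda_0=0$,
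$$
P(\Lambda_m\le s<\Lambda_{m+1})=\mathcal H_m\Bigl(\tfrac{\beta^2}{4}s\,;\ \tfrac\beta2(a+1)\Bigr).
$$
\end{theorem}

\begin{theorem}\label{thm:bulk}
The same convergence and extension statements hold for
\begin{equation}\label{S}
\mathcal S_m(\zeta;\alpha)=\sum_{k\ge m}\Bigl(\sum_{l+r=k-m}\tau(l,m,r)\Bigr)\widehat D_k\,\zeta^{\Delta_k}
\sum_{\lambda,\mu}\omega_k(\lambda,\mu)\,[\rho_k]_\lambda[\rho_k+\nu_k]_\mu\,(\ii\zeta)^{|\lambda|+|\mu|}.
\end{equation}
If $N(x)$ is the number of points of $\Sine$ in $[0,x]$, then for all $\beta>0$ and $x>0$,
$$
P(N(x)=m)=\mathcal S_m(\pi\beta x\,;\,1).
$$
\end{theorem}

At a point $\alpha_0$ that is not admissible, the extension is again given by an absolutely convergent series. Take a rectangle in $\RE\alpha>0$ that surrounds $\alpha_0$ and crosses the real axis at admissible points. Then replace each term $f(\alpha)$ by $\frac1{2\pi\ii}\oint f(\alpha)\frac{d\alpha}{\alpha-\alpha_0}$.

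Formulas for these probabilities were previously available at special parameters. At $\beta=1,2,4$ they are expressed through Fredholm determinants and Painlev\'e functions; see \cite{TW,FB}. When $\frac\beta2(a+1)$ is an integer, Forrester \cite{F94} wrote the law of $\Lambda_1$ as a hypergeometric function of matrix argument, and for even $\beta$ such functions give the correlations \cite{FB}. For general $\beta$ the limits have been characterized by diffusions \cite{RR,VV}, partial differential equations \cite{Ru}, loop equations \cite{BH} and DLR equations \cite{As}. Qu and Valk\'o \cite{QV} represent the $\Sine$ pair correlation through a diffusion, and Fang \cite{Fa} has obtained the first corrections to the short distance behavior of the correlations. We know of no earlier explicit formula for the laws in Theorems \ref{thm:hard} and \ref{thm:bulk} at general parameters.

The closest precedent is the work of Gamayun, Iorgov and Lisovyy \cite{GIL}. They expanded Painlev\'e tau functions, and with them the $\beta=2$ gap probabilities, in Nekrasov's sums over pairs of partitions \cite{Ne}; see \cite{GL} for a proof in the Painlev\'e VI case. The appendix shows that $\omega_k$ is a Nekrasov weight. For general $\beta$ there is no Fredholm determinant to start from, and the inclusion--exclusion coefficients $(-1)^{k-m}\binom km$ are deformed into \eqref{tau}.

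\subsection*{Finite ensembles}

Both theorems come from an identity at finite $n$. For $h>0$ and parameters $A,B$, consider the following measures on ordered $n$-tuples:
\begin{align*}
\text{(L)}\quad d\Pi&=\prod_{i<j}|x_i-x_j|^{2g}\prod_j x_j^A\,|x_j-h|^B e^{-x_j}\,dx_j, && x_j>0,\\
\text{(C)}\quad d\Pi&=\prod_{i<j}|e^{\ii\theta_i}-e^{\ii\theta_j}|^{2g}\prod_j|e^{\ii\theta_j}-1|^A\,|e^{\ii\theta_j}-e^{\ii h}|^B\,d\theta_j, && 0<\theta_j<2\pi .
\end{align*}
In case (C) we assume $h<\pi/3$. Let $I_m(h)$ be the mass of the configurations having exactly $m$ points in $(0,h)$. For $A=\alpha-1$ and $B=0$ the total mass is given by the Laguerre and Morris forms of Selberg's integral \cite[Chapter 4]{FB}:
\begin{equation}\label{Z}
Z_n^{\rm L}(\alpha)=\prod_{j=0}^{n-1}\frac{\Gamma(\alpha+gj)\Gamma(g+gj)}{\Gamma(g)},\qquad
Z_n^{\rm C}(\alpha)=Z_n^{\rm L}(\alpha)\prod_{j=0}^{n-1}\frac{2\pi}{\Gamma(\frac{1+\alpha}{2}+gj)^2}.
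\end{equation}
For these $A,B$ put $p_{n,m}(h;\alpha)=I_m(h)/Z_n(\alpha)$. This is holomorphic on $\RE\alpha>0$, and is a probability when $\alpha$ is real. We treat the two cases together, using the following table.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c|c}
 & q & \hat q & T_{k,m} & D^*_k & \Theta_k(\lambda,\mu)\\ \hline
\text{(L)} & -h & h & \tau(0,m,k-m) & D_k & 1\\
\text{(C)} & 1-e^{-\ii h} & q/\ii & \sum_{l+r=k-m}\tau(l,m,r) & \widehat D_k & [\rho_k]_\lambda[\rho_k+\nu_k]_\mu
\end{array}
$$
Powers of $\hat q$ are principal values.

\begin{theorem}\label{thm:finite}
Let $g>0$, let $\alpha$ be nonreal with $\RE\alpha>0$, and put $R_{n,k}=\prod_{i=0}^{k-1}\frac{\Gamma(\alpha+g(n+i))}{\Gamma(g(n-i))}$. Then
\begin{equation}\label{finite}
\begin{split}
p_{n,m}(h;\alpha)=\sum_{k=m}^n T_{k,m}D_k^*R_{n,k}\,\hat q^{\Delta_k}\sum_{\lambda,\mu}{}&\omega_k(\lambda,\mu)\,\Theta_k(\lambda,\mu)\\
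&\times[g(n-k)]_\lambda\,[\nu_k+g(n-k)]_\mu\;q^{|\lambda|+|\mu|},
\end{split}
\end{equation}
where the inner sum is taken as a power series in $q$.
\end{theorem}

\noindent
{\bf Remark 1.} The first terms agree with the classical formulas. For $\beta=1$ and $a=0$, the terms of $\mathcal H_0$ up to order $s^2$ are regular at $\alpha=\frac12$. They give $1-s^{1/2}+\frac13s^{3/2}-\frac1{12}s^2$, which is the start of Edelman's law $e^{-s/2-\sqrt s}$ \cite{Ed}. For $\beta=2$, the term $k=2$ of $\mathcal S_0$ begins with $\frac{\pi^2x^4}{36}-\frac{\pi^4x^6}{675}$, as does the correction to $1-x$ in the sine kernel determinant.

\bigskip
\noindent
{\bf Remark 2.} At admissible parameters, the bounds of Section \ref{sec:conv} allow the series to be differentiated termwise in $\zeta$ and summed against any polynomial in $m$. Theorem \ref{thm:bulk} therefore also gives the spacing density $\frac{d^2}{dx^2}P(N(x)=0)$ and the pair correlation function $\frac{d^2}{dx^2}E\binom{N(x)}2$ of $\Sine$.

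\subsection*{Overview of the proof}

In Section \ref{sec:ode} we show that the integral of the characteristic polynomial solves a linear differential system in $h$, with exponents $\Delta_0,\dots,\Delta_n$ at $h=0$. The index $k$ counts the points that cluster at the origin as $h\to0$. We find the coefficient of the $k$th Frobenius solution by moving to parameters at which it dominates. The system and its connection problem were studied for the Jacobi weight by Forrester and Rains \cite{FR}, and the contour argument we use is that of Dotsenko and Fateev \cite{DF}.

In Section \ref{sec:part} we identify each Frobenius solution with a sum over pairs of partitions. Expansions of this kind for Selberg-type integrals are familiar in the physics literature on the AGT correspondence \cite{AGT,MMS,GLF}. Our proof is direct: a discrete integration by parts, modeled on Nekrasov's equations as presented in \cite{BGG}, produces the same differential system.

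In Section \ref{sec:conv} we let $n\to\infty$. The sine coefficients and the weights both have small denominators, with poles that can be dense on the real $\alpha$ axis. The main estimate shows that they cost only a factor $C^{k^2+|\lambda|+|\mu|}$, which the other factors absorb. The maximum principle then covers the exceptional parameters.

\subsection*{Comparison with the soft edge}

The method expands about an interval of length zero. The Tracy--Widom laws concern a half-line, where no such starting point is available. They are limits of the hard edge laws as $a\to\infty$ \cite{RR}, but we do not obtain a convergent series for them.

\section{The differential system}\label{sec:ode}

In this section $(A,B,g)$ ranges over the complex domain
$$
\Omega=\{\RE A>-1,\ \RE B>-1,\ \RE g>0\},
$$
and $\Delta_p=p(A+B+1)+gp(p-1)$. In case (L) set $\epsilon=0$, $\gamma=1$ and $t=h$. In case (C) set
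$$
\epsilon=1,\qquad \gamma=-g(n-1)-1-\tfrac12(A+B),\qquad t=1-e^{\ii h},\qquad x_j=1-e^{\ii\theta_j}.
$$
In both cases $q=-t/(1-\epsilon t)$, and the numbers
$$
\kappa_p=\gamma+\epsilon\bigl(A+B+2+g(n-1+p)\bigr),\qquad p\ge0,
$$
have positive real part. Let $P(w)=\prod_j(w-x_j)$ and define
$$
\Phi_m(w)=e^{\ii\epsilon nBh/2}\int P(w)\,d\Pi,
$$
the integral being over the configurations counted by $I_m$. This is a polynomial in $w$ whose $w^n$ coefficient is $e^{\ii\epsilon nBh/2}I_m(h)$.

\subsection{The equation}

\begin{lemma}\label{lem:ode}
As a function of $h$, each $\Phi_m$ solves
\begin{equation}\label{ode}
q\,\partial_q\Phi=\mathcal R\Phi+\frac{q}{1-\epsilon q}\,\mathcal L\Phi ,
\end{equation}
where $\mathcal R$ and $\mathcal L$ act on polynomials of degree at most $n$ by
\begin{align*}
\mathcal Rw^p&=\Delta_pw^p+(n-p)\kappa_pw^{p+1},\\
\mathcal Lw^p&=\bigl((n-p)\kappa_p+\epsilon Bp\bigr)w^p+(\Delta_p-Bp)w^{p-1}.
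\end{align*}
\end{lemma}

\begin{proof}
Integrated in $h$, the claim is an identity between holomorphic functions on $\Omega$. So we may assume $A,B,g>1$. On the domain of integration, $e^{\ii\epsilon nBh/2}d\Pi$ is a constant multiple of $J\,dx$, where
$$
J=\prod_{i<j}(x_i-x_j)^{2g}\prod_jx_j^A(x_j-t)^Be(x_j),\qquad \frac{e'(x)}{e(x)}=-\frac{\gamma}{1-\epsilon x}.
$$
In case (C) this follows from $|e^{\ii\theta}-e^{\ii\theta'}|=\pm\ii e^{-\ii(\theta+\theta')/2}(e^{\ii\theta}-e^{\ii\theta'})$. The function $J$ vanishes on the boundary of the domain. Put
$$
\sigma(x)=x(1-\epsilon x),\qquad v_0(x)=(A+1)(1-\epsilon x)-(\gamma+\epsilon)x,\qquad v(x)=v_0(x)+\frac{B\sigma(x)}{x-t}.
$$
Since $P(w)/(w-x_i)$ does not depend on $x_i$, integration by parts gives
\begin{equation}\label{ibp}
0=\int\sum_i\partial_{x_i}\Bigl[\frac{\sigma(x_i)P(w)J}{w-x_i}\Bigr]dx
=\int P(w)\sum_i\frac{v(x_i)+2g\sigma(x_i)\sum_{j\ne i}\frac1{x_i-x_j}}{w-x_i}\,J\,dx .
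\end{equation}
The last sum is the sum of the principal parts of $(g\sigma P''+vP')/P$ at the points $x_i$. This rational function of $w$ tends to $-n\kappa_0$ at infinity. Its only other pole is at $w=t$, with residue $B\sigma(t)P'(t)/P(t)=\sigma(t)\,\partial_t\log J$. Hence \eqref{ibp} reads
$$
\sigma(t)\,\partial_t\Phi_m=(w-t)\bigl[g\sigma\Phi_m''+v\Phi_m'+n\kappa_0\Phi_m\bigr].
$$
The right side is $(\mathcal R-t\mathcal L)\Phi_m$, with $\mathcal L=g\sigma\partial_w^2+v_0\partial_w+n\kappa_0$ and $\mathcal R=w\mathcal L+B\sigma\partial_w$. These operators act on monomials as stated. Finally, $\sigma(t)\partial_t=q\partial_q$ and $-t=q/(1-\epsilon q)$.
\end{proof}

Let $\Omega'$ be the subset of $\Omega$ on which $\Delta_k-\Delta_p\notin\mathbb Z$ for $0\le p<k\le n$. It is the complement of a locally finite union of complex hyperplanes, and so it is connected. On $\Omega'$ the triangular operator $\mathcal R$ has simple eigenvalues $\Delta_0,\dots,\Delta_n$. Its eigenvectors have degree exactly $n$, because $\kappa_p\ne0$.

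By the Frobenius theory \cite[Chapter 4]{CL}, for each $k$ there is a unique formal solution of \eqref{ode} of the form
$$
\Psi_k=\hat q^{\Delta_k}\sum_{j\ge0}\psi_{k,j}\,q^j,\qquad \psi_{k,0}\ \text{monic of degree } n.
$$
These series converge for $\epsilon|q|<1$, depend holomorphically on the parameters in $\Omega'$, and form a basis of solutions. Write $\hat q^{\Delta_k}F_k(q)$ for the $w^n$ coefficient of $\Psi_k$, so that $F_k(0)=1$. Expanding $\Phi_m$ in this basis,
\begin{equation}\label{expand}
e^{\ii\epsilon nBh/2}I_m(h)=\sum_{k=0}^nt_{k,m}\,\hat q^{\Delta_k}F_k(q),
\end{equation}
with coefficients $t_{k,m}$ that are holomorphic on $\Omega'$.

\subsection{Connection coefficients}

\begin{proposition}\label{prop:conn}
Let $g>0$, $B=0$ and $A=\alpha-1$ with $\alpha$ nonreal. Then $t_{k,m}=0$ for $k<m$, while $t_{k,m}=Z_n(\alpha)\,T_{k,m}D_k^*R_{n,k}$ for $k\ge m$.
\end{proposition}

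\begin{proof}
Fix $k$. We first take real parameters in $\Omega'$ for which
\begin{equation}\label{regime}
A+B+1+2g(k-1)<0<A+B+1+2gk,\qquad gk<1,
\end{equation}
omitting the first inequality when $k=0$. These form a nonempty open subset of $\mathbb R^3$. Since $\Delta_{p+1}-\Delta_p=A+B+1+2gp$, the exponent $\Delta_k$ is strictly the smallest. Therefore $t_{k,m}=\lim_{h\to0}h^{-\Delta_k}I_m(h)$.

To evaluate the limit, in case (C) take the angles in $(-\pi,\pi)$. Write the $k$ points closest to zero as $h\xi_1,\dots,h\xi_k$, and call the others $\eta_j$. As $|\eta_j-h\xi_i|\le2|\eta_j|$, the integrand of $h^{-\Delta_k}I_m(h)$ in these variables is at most a constant times
$$
f(\xi)\prod_j|\eta_j|^{A+2gk}|\eta_j-h|^Be^{-|\eta_j|/2},\qquad
f(\xi)=\prod_{i<j}|\xi_i-\xi_j|^{2g}\prod_i|\xi_i|^A|\xi_i-1|^B.
$$
The function $f$ is integrable on $\mathbb R^k$, by $|\xi_i-\xi_j|\le(1+|\xi_i|)(1+|\xi_j|)$ and the first inequality in \eqref{regime}. The exponents $A+2gk$, $B$ and $A+B+2gk$ all exceed $-1$. Thus the factors in $\eta_j$ are bounded in some $L^p$ with $p>1$ as $h\to0$, and they have uniform exponential tails. By Vitali's theorem we may take the limit inside the integral.

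Let $S(l,m,r)$ be the integral of $f$ over the ordered configurations with $l$, $m$ and $r$ points in $(-\infty,0)$, $(0,1)$ and $(1,\infty)$. We have found that $t_{k,m}=0$ for $k<m$, and that otherwise
\begin{equation}\label{tkm}
t_{k,m}=Z_{n-k}(A+B+1+2gk)\sum_{l+r=k-m}S(l,m,r),
\end{equation}
where only $l=0$ occurs in case (L). Selberg's formula is
\begin{equation}\label{selberg}
S(0,k,0)=\prod_{j=0}^{k-1}\frac{\Gamma(A+1+gj)\Gamma(B+1+gj)\Gamma(g+gj)}{\Gamma(A+B+2+g(k-1+j))\Gamma(g)} .
\end{equation}

The other integrals reduce to this one. Fix $k-1$ points, distributed among the three intervals as $(l,m,r)$. The function $x^A(x-1)^B\prod_i(x-\xi_i)^{2g}$ is holomorphic in the upper half plane and decays faster than $1/|x|$, so its integral over $\mathbb R$ vanishes. Its phase is multiplied by $e^{-\ii\pi d}$ when $x$ moves to the right past a point with exponent $d$. Multiply by the remaining factors of $f$, integrate over the $k-1$ points, and sum the geometric series of phases within each interval. This gives $\sum_{j=1}^3e^{-\ii\pi\phi_j}X_j=0$, where
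\begin{align*}
X_1&=\sn{g(l+1)}\,S(l+1,m,r), & \phi_1&=gl,\\
X_2&=\sn{g(m+1)}\,S(l,m+1,r), & \phi_2&=A+2gl+gm,\\
X_3&=\sn{g(r+1)}\,S(l,m,r+1), & \phi_3&=A+B+2g(l+m)+gr .
\end{align*}
The $X_j$ are real. Multiplying by $e^{\ii\pi\phi_3}$ or $e^{\ii\pi\phi_1}$ and taking imaginary parts, we get
$$
X_1=-\frac{\sn{B+g(k-1-l)}}{\sn{A+B+g(k-1+m)}}X_2,\qquad
X_3=-\frac{\sn{A+g(k-1-r)}}{\sn{A+B+g(k-1+m)}}X_2 .
$$
Iterating from $(0,k,0)$, for $l+m+r=k$ we obtain
\begin{equation}\label{ratio}
\frac{S(l,m,r)}{S(0,k,0)}=(-1)^{l+r}\binom{k}{l,m,r}_{\!g}
\frac{\prod_{j=k-l}^{k-1}\sn{B+gj}\prod_{j=k-r}^{k-1}\sn{A+gj}}{\prod_{j=m}^{k-1}\sn{A+B+g(k-1+j)}} .
\end{equation}

By \eqref{Z}, \eqref{selberg} and \eqref{ratio}, the right side of \eqref{tkm} is meromorphic on $\Omega$. Since $\Omega'$ is connected, our evaluation of $t_{k,m}$ holds on all of $\Omega'$, which contains the parameters of the proposition. At those parameters \eqref{ratio} is $\tau(l,m,r)$. Also, by \eqref{Z},
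$$
\frac{Z^{\rm L}_{n-k}(\alpha+2gk)}{Z^{\rm L}_n(\alpha)}=\frac{\Gamma(g)^k\,R_{n,k}}{\prod_{j=0}^{2k-1}\Gamma(\alpha+gj)},
$$
and the ratio in case (C) has the extra factor $\widehat D_k/D_k$. Multiplying by \eqref{selberg} gives $D_k^*R_{n,k}$.
\end{proof}

\section{Sums over partitions}\label{sec:part}

From now on $g>0$, $B=0$ and $A=\alpha-1$. In view of \eqref{expand} and Proposition \ref{prop:conn}, Theorem \ref{thm:finite} follows from the next statement.

\begin{proposition}\label{prop:blocks}
For nonreal $\alpha$, the inner sum in \eqref{finite} is $F_k(q)$.
\end{proposition}

Put $N=n-k$, $\nu=\nu_k$ and $\delta=\alpha+g(n-1)$. The factor $[gN]_\lambda$ in \eqref{finite} vanishes unless $\lambda$ has at most $N$ rows. Encode such a pair $(\lambda,\mu)$ by the point $z\in\mathbb C^n$ with coordinates
$$
\delta+g(k-j)+\mu_j\quad(1\le j\le k),\qquad\text{followed by}\qquad g(N-i)+\lambda_i\quad(1\le i\le N).
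$$
Let $\mathcal Z$ be the set of these points, and let $z^0$ correspond to $(\emptyset,\emptyset)$. The coordinates of $z$ are distinct, and differences between the two groups are nonreal. Moreover,
$$
E(z):=\sum_iz_i-g\binom n2=\Delta_k+|\lambda|+|\mu| .
$$
Introduce the functions
$$
G(x)=\frac{x\,\Gamma(x+g)}{\Gamma(x+1-g)},\quad U_+(u)=(u-g(n-1))(\gamma+\epsilon(u+1)),\quad U_-(u)=u(u-\delta),
$$
and the weight
\begin{equation}\label{W}
W(z)=\prod_{i<j}\frac{G(z_i-z_j)}{G(z^0_i-z^0_j)}\ \prod_i\prod_{c=1}^{z_i-z_i^0}\frac{U_+(z_i^0+c-1)}{U_-(z_i^0+c)} .
\end{equation}
We will show that $F_k(q)=\sum_zW(z)q^{|\lambda|+|\mu|}$, and then evaluate $W$.

\subsection{Summation by parts}

Let $a_i^\pm(z)=\prod_{j\ne i}\frac{z_i-z_j\pm g}{z_i-z_j}$. Both $G(x+1)/G(x)$ and $G(-x-1)/G(-x)$ equal $\frac{(x+1)(x+g)}{x(x+1-g)}$. So whenever $z$ and $z+e_i$ are both in $\mathcal Z$,
\begin{equation}\label{balance}
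W(z+e_i)\,U_-(z_i+1)\,a_i^-(z+e_i)=W(z)\,U_+(z_i)\,a_i^+(z).
\end{equation}
There are no boundary terms. Indeed, let $z\in\mathcal Z$. If $z+e_i\notin\mathcal Z$, then the preceding row has the same length, so that $a_i^+(z)=0$. If $z-e_i\notin\mathcal Z$, then either the next row has the same length and $a_i^-(z)=0$, or $z_i\in\{0,\delta\}$ and $U_-(z_i)=0$.

Let $Q_z(u)=\prod_i(u-z_i)$, and abbreviate $\hat q^{\Delta_k}q^{|\lambda|+|\mu|}$ to $q^{E(z)}$. Since $Q_z(u)/(u-z_i)$ does not depend on $z_i$, summing \eqref{balance} gives the identity of formal series
\begin{equation}\label{sbp}
\sum_{z\in\mathcal Z}W(z)q^{E(z)}\sum_i\bigl(q\,U_+(z_i)a_i^+(z)-U_-(z_i)a_i^-(z)\bigr)\frac{Q_z(u)}{u-z_i}=0 .
\end{equation}
By partial fractions,
$$
\pm g\sum_i\frac{U_\pm(z_i)a_i^\pm(z)}{u-z_i}=U_\pm(u)\frac{Q_z(u\pm g)}{Q_z(u)}-P_\pm(u),
$$
where $P_\pm$ is the polynomial part of the first term on the right. At infinity,
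$$
\frac{Q_z(u\pm g)}{Q_z(u)}=1\pm\frac{ng}{u}+\frac{\pm g\sum_iz_i+g^2\binom n2}{u^2}+O(u^{-3}),
$$
and therefore
$$
P_+=U_++ng(\gamma+\epsilon(u+1))+\epsilon gE(z),\qquad P_-=U_--ng(u-\delta)-gE(z).
$$
Multiplication by $E(z)$ is the action of $q\partial_q$. Hence \eqref{sbp} says that $\mathcal Q=\sum_zW(z)q^{E(z)}Q_z$ satisfies
\begin{equation}\label{baxter}
(1-\epsilon q)\,q\partial_q\mathcal Q=(\mathcal M_-+q\mathcal M_+)\mathcal Q,
\end{equation}
where, with $\nabla_\pm f(u)=(f(u\pm g)-f(u))/g$,
$$
\mathcal M_-=-(u-\delta)(u\nabla_-+n),\qquad
\mathcal M_+=(\gamma+\epsilon(u+1))\bigl(n-(u-g(n-1))\nabla_+\bigr).
$$

This is \eqref{ode} in another basis. To see it, let $f_p(u)=\prod_{j=0}^{p-1}(u-\delta-gj)$. Then
$$
(u-\delta)\nabla_-f_p=-pf_p,\qquad \nabla_+f_p=pf_{p-1},\qquad uf_p=f_{p+1}+(\delta+gp)f_p .
$$
Since $\kappa_p=\gamma+\epsilon(\delta+gp+1)$, these relations yield
\begin{align*}
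\mathcal M_-f_p&=\Delta_pf_p-(n-p)f_{p+1},\\
(\epsilon\mathcal M_-+\mathcal M_+)f_p&=(n-p)\kappa_pf_p-\Delta_p\kappa_{p-1}f_{p-1}.
\end{align*}
The linear isomorphism $w^p\mapsto f_p\prod_{j=p}^{n-1}(-\kappa_j)$ thus carries $\mathcal R$ to $\mathcal M_-$ and $\mathcal L$ to $\epsilon\mathcal M_-+\mathcal M_+$. It turns \eqref{ode} into \eqref{baxter} and preserves the coefficient of degree $n$. By uniqueness of formal solutions, it maps $\Psi_k$ to $\mathcal Q$. As each $Q_z$ is monic, $F_k(q)=\sum_zW(z)q^{|\lambda|+|\mu|}$.

\subsection{Evaluating the weight}

It remains to check that
\begin{equation}\label{Wformula}
W(z)=\omega_k(\lambda,\mu)\,\Theta_k(\lambda,\mu)\,[gN]_\lambda\,[\nu+gN]_\mu .
\end{equation}
We split \eqref{W} into three parts. Below, $(x)_d$ is the rising factorial.

The factors $U_\pm$ contribute
\begin{equation}\label{part1}
\Theta_k(\lambda,\mu)\,\frac{[-gk]_\lambda}{[g(N-1)+1]_\lambda\,[1-\alpha-gk]_\lambda}\cdot
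\frac{[\nu-gk]_\mu}{[\nu+g(N-1)+1]_\mu\,[g(k-1)+1]_\mu},
\end{equation}
with $\Theta_k$ coming from $\gamma+\epsilon(u+1)$.

Next take the pairs within one group. Sorting the boxes in row $i$ of $\lambda$ by the value of $\lambda_c'$ gives
$$
\prod_{c=1}^{\lambda_i}\bigl(x+\lambda_i-c+g(\lambda_c'-i)\bigr)=(x+g(N-i))_{\lambda_i}\prod_{j=i+1}^N\frac{(x+g(j-i-1))_{\lambda_i-\lambda_j}}{(x+g(j-i))_{\lambda_i-\lambda_j}} .
$$
Also
$$
\frac{G(d+gr)}{G(gr)}=\frac{(g+gr)_d}{(gr)_d}\cdot\frac{(1+gr)_d}{(1+g(r-1))_d}.
$$
Apply the first identity at $x=g$ and at $x=1$, to both $\lambda$ and $\mu$. The pairs within groups are then seen to contribute
\begin{equation}\label{part2}
\frac{[gN]_\lambda\,[g(N-1)+1]_\lambda}{H_\lambda}\cdot\frac{[gk]_\mu\,[g(k-1)+1]_\mu}{H_\mu}.
\end{equation}

Last, the differences between the groups are $y_j+gi-\lambda_i$. The product
$$
\prod_{i=1}^NG(y+gi)=\frac{\Gamma(y+g+gN)\,\Gamma(y+1+gN)}{\Gamma(y+g)\,\Gamma(y+1)}
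$$
telescopes. So for $\lambda=\emptyset$ these pairs contribute
\begin{equation}\label{part3}
\frac{[\nu+gN]_\mu\,[\nu+g(N-1)+1]_\mu}{[\nu]_\mu\,[\nu+1-g]_\mu}.
\end{equation}
Each box $(i,c)$ of $\lambda$ adds, for each $j$, the factor
$$
\frac{G(x-1)}{G(x)}=\frac{x-1}{x-1+g}\cdot\frac{x-g}{x},\qquad x=y_j+gi-c+1 .
$$
These factors telescope down each column, and their product is the second line of \eqref{omega}. Multiplying it by \eqref{part1}, \eqref{part2} and \eqref{part3} gives \eqref{Wformula}. This proves Proposition \ref{prop:blocks} and Theorem \ref{thm:finite}.

\section{Convergence of the series}\label{sec:conv}

Fix $g$, $K$ and $L$. In this section $C$ denotes constants that depend only on these three numbers. Set $h=\zeta/(gn)$, and let $b_n(k,\lambda,\mu)$ be the general term of \eqref{finite}, taken to be zero for $k>n$. For $k=0$ only $(\emptyset,\emptyset)$ contributes, and that term equals one.

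\begin{proposition}\label{prop:bound}
There is an $n_0$ such that, for $n\ge n_0$, $\alpha\in\mathcal A_K$, $0<\zeta\le L$ and $k\ge\max(m,1)$,
$$
\sum_{\lambda,\mu}2^{|\lambda|+|\mu|}\,|b_n(k,\lambda,\mu)|\le\exp\bigl(Ck^2-gk^2\log k\bigr).
$$
\end{proposition}

We first deduce the main theorems from this bound.

\begin{proof}[Proof of Theorems \ref{thm:hard} and \ref{thm:bulk}]
Fix $k,\lambda,\mu$ and let $n\to\infty$. Then
$$
R_{n,k}\,\hat q^{\Delta_k}\to\zeta^{\Delta_k},\qquad
(gn)^{-|\lambda|-|\mu|}\,[g(n-k)]_\lambda[\nu_k+g(n-k)]_\mu\to1,
$$
while $gnq\to-\zeta$ in case (L) and $gnq\to\ii\zeta$ in case (C). So $b_n(k,\lambda,\mu)$ converges to the corresponding term of \eqref{H} or \eqref{S}. The convergence is uniform for $\alpha\in\mathcal A_K$ and $\zeta$ in compact subsets of $(0,\infty)$.

By Fatou's lemma the limiting terms obey the bound of Proposition \ref{prop:bound}. All the series therefore converge absolutely and uniformly on $\mathcal A_K$, and their tails are small uniformly in $n\ge n_0$. A real point of $\mathcal A_K$ is a limit of nonreal points of $\mathcal A_{2K}$, so for large $n$ the identity \eqref{finite} extends by continuity to all of $\mathcal A_K$. Consequently $p_{n,m}(\zeta/(gn);\alpha)$ converges to $\mathcal H_m(\zeta;\alpha)$ or $\mathcal S_m(\zeta;\alpha)$, uniformly on $\mathcal A_K$ and locally uniformly in $\zeta$.

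Any point of the right half plane lies inside a rectangle in that half plane whose boundary crosses the real axis at admissible points. This boundary is contained in a single $\mathcal A_K$. By the maximum principle the holomorphic functions $p_{n,m}$ converge uniformly inside the rectangle. This gives the holomorphic extension, its continuity in $\zeta$, and the termwise Cauchy formula stated after Theorem \ref{thm:bulk}.

In case (L) take $\alpha=g(a+1)$ and $\zeta=g^2s$. Then $p_{n,m}$ is the probability under \eqref{laguerre} that exactly $m$ of the points $\frac ng x_j$ lie in $(0,s)$. By the theorem of \cite{RR} quoted in the introduction, it tends to $P(\Lambda_m\le s<\Lambda_{m+1})$ for all but countably many $s$. This last probability is right continuous in $s$, and $\mathcal H_m$ is continuous. Theorem \ref{thm:hard} follows for every $s$.

In case (C) take $\alpha=1$ and $\zeta=2\pi gx$. Then $p_{n,m}$ is the probability that the circular $\beta$-ensemble has exactly $m$ angles in $(0,2\pi x/n)$. The point process $\{n\theta_j/2\pi\}$ converges in law to the translation invariant process $\Sine$ \cite{KS,Na}. This proves Theorem \ref{thm:bulk}.
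\end{proof}

\subsection{Summing the terms}

Proposition \ref{prop:bound} rests on the following estimate, which separates the two partitions. We prove it in the next subsection.

\begin{lemma}\label{lem:omega}
For $\alpha\in\mathcal A_K$ and $k\ge1$,
$$
|\omega_k(\lambda,\mu)|\le C^{k^2+|\lambda|+|\mu|}\,\frac1{H_\lambda}\cdot\frac{[gk]_\mu^2}{H_\mu}\prod_{(j,c)\in\mu}\frac1{(k+c)^2}.
$$
\end{lemma}

We also use the identities
\begin{equation}\label{cauchy}
\sum_\lambda\frac{|[x]_\lambda|^2}{H_\lambda}\,t^{|\lambda|}=(1-t)^{-|x|^2/g},\qquad
\sum_\lambda\frac{t^{|\lambda|}}{H_\lambda}=e^{t/g},\qquad 0\le t<1 .
\end{equation}
The first is the Cauchy identity for Jack polynomials, with the two sets of power sums specialized to $x/g$ and $\bar x/g$ \cite[Section VI.10]{Mac}. The second follows by comparing terms of top degree in $x$.

\begin{proof}[Proof of Proposition \ref{prop:bound}]
We begin with the factors that do not involve the partitions. Since $|\sin\pi w|\ge2\dist(w,\mathbb Z)$, each of the at most $k$ denominators in \eqref{tau} is at least $K^{-2k}$ in modulus. (The factor $\sn\alpha$ occurs there only for $k=1$ and $m=0$, where $\tau$ is $0$ or $-1$.) Thus $|T_{k,m}|\le C^{k^2}$.

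The inequalities $|\Gamma(w)|\le\Gamma(\RE w)$ and $\Gamma(x+d)\le(x+d)^d\,\Gamma(x)$, for $x,d>0$, give $|R_{n,k}|\le(Cn)^{\RE\Delta_k}$. As $|\hat q|\le C/n$, we have $|R_{n,k}\hat q^{\Delta_k}|\le C^{k^2}$.

By Stirling's formula, $\log|\Gamma(w+gj)|=gj\log k+O(k)$ for $0\le j\le2k$, uniformly for $w$ in compact subsets of the right half plane. Hence
$$
\log|D_k|=-2gk^2\log k+O(k^2),\qquad \log|\widehat D_k|=-gk^2\log k+O(k^2).
$$

It remains to bound the sum over partitions by $C^{k^2}$. By Lemma \ref{lem:omega} and $|q|\le C/n$, it is at most $C^{k^2}$ times a product of two sums. Let $\vartheta_\lambda$ equal $1$ in case (L) and $|[\rho_k]_\lambda|$ in case (C). By the Cauchy--Schwarz inequality, the sum over $\lambda$ is at most
$$
\sum_\lambda\frac{|[g(n-k)]_\lambda|\,\vartheta_\lambda}{H_\lambda}\Bigl(\frac Cn\Bigr)^{|\lambda|}
\le\Bigl(\sum_\lambda\frac{[g(n-k)]_\lambda^2}{H_\lambda}\Bigl(\frac{2C^2}{n^2}\Bigr)^{|\lambda|}\Bigr)^{1/2}
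\Bigl(\sum_\lambda\frac{\vartheta_\lambda^2}{H_\lambda}2^{-|\lambda|}\Bigr)^{1/2}.
$$
By \eqref{cauchy}, the first factor on the right is bounded for large $n$. The second is at most $C^{k^2}$, because $|\rho_k|\le Ck$.

A box $(j,c)$ of $\mu$ contributes at most $C(n+c)$ to $[\nu_k+g(n-k)]_\mu$, and at most $C(k+c)$ to $\Theta_k$. So the sum over $\mu$ is at most
$$
\sum_\mu\frac{[gk]_\mu^2}{H_\mu}\prod_{(j,c)\in\mu}C\Bigl(\frac1{k+c}+\frac1n\Bigr).
$$
For $n\ge4C$ each factor in the product is at most $\frac12$ unless $k+c\le4C$. Since $j\le k$, there are only boundedly many such boxes. By \eqref{cauchy} the sum is at most a constant times $2^{gk^2}$.
\end{proof}

\subsection{Small denominators}

\begin{proof}[Proof of Lemma \ref{lem:omega}]
We take the three factors of \eqref{omega} in turn.

In row $i$ of $\lambda$, the ratio $[-gk]_\lambda/[1-\alpha-gk]_\lambda$ has the factors $1+(\alpha-1)/d_c$, where $d_c=c-\alpha-gr$ and $r=k+i-1\ge1$. At most one $c\le\lambda_i$ has $|d_c|<\fr{}{}12$. If there is one, then $gr\le2\lambda_i$, and so $|d_c|\ge K^{-r}\ge C^{-\lambda_i}$. The ratio is therefore at most $C^{|\lambda|}$ in modulus.

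A box $(j,c)$ of $\mu$ has $j\le k$. Its factor in $[\nu-gk]_\mu$ is $\alpha+g(k-j)+c-1$, which in modulus is at most $C$ times its factor in $[gk]_\mu$. Its factors in $[\nu]_\mu$ and $[\nu+1-g]_\mu$ have real part at least $(k+c)/C$.

The second line of \eqref{omega} is, in modulus, a product of $2k$ expressions
$$
\prod_{c=1}^{\lambda_1}\frac{|v-c|}{|d_c|},\qquad d_c=v-c+g\lambda_c',
$$
where $v=y_j+g$ or $v=y_j+1$. Put $Y=\RE v$ and $U=g|\lambda|/Y$. Then $k/C\le Y\le C(k+\mu_j)$, and so $U\le C|\lambda|/k$.

The factors with $c\le Y$ are at most one. For $c>Y$ we have $g\lambda'_c\le g|\lambda|/c\le U$, and the factor is at most $1+g\lambda_c'/|d_c|$. Since $\lambda'$ is nonincreasing, $\RE d_c$ falls by at least one at each step. We divide the indices $c>Y$ into three classes.
\begin{itemize}
\item Those with $|\RE d_c|\ge Y$ contribute at most $\exp(\sum_cg\lambda_c'/Y)=e^U$.
\item Next take those with $\frac12\le|\RE d_c|<Y$. For each integer $p\ge1$, at most two of them have $|\RE d_c|\in[p-\frac12,p+\frac12)$. Together they contribute at most $\prod_{1\le p\le Y+1}(1+2U/p)^2\le4^{2U+Y+2}$.
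\item At most one index has $|\RE d_c|<\frac12$. For it, $d_c\in\alpha+gr+\mathbb Z$ with $1\le r\le2k+\lambda'_c\le2k+U/g$. It contributes at most $(1+U)K^{2k+U/g}$.
\end{itemize}
Each of the $2k$ expressions is thus at most $C^{k+\mu_j+|\lambda|/k}$. Their product is at most $C^{k^2+|\lambda|+|\mu|}$.
\end{proof}

\section*{Appendix}

We record the symmetric form of $\omega_k$, which is not needed for the proofs. Let
$$
\mathcal E(x)=\prod_{(i,c)\in\lambda}\bigl(x-(\lambda_i-c+1)-g(\mu'_c-i)\bigr)\prod_{(j,c)\in\mu}\bigl(x+\mu_j-c+g(\lambda_c'-j+1)\bigr).
$$
Then, as rational functions of $\alpha$ and $g$, and with $\nu=\nu_k$,
\begin{equation}\label{nek}
\omega_k(\lambda,\mu)=\frac{[-gk]_\lambda\,[\nu-gk]_\mu\ [gk-\nu]_\lambda\,[gk]_\mu}{H_\lambda\,H_\mu\,\mathcal E(\nu)\,\mathcal E(\nu+1-g)} .
\end{equation}
This is Nekrasov's $U(2)$ weight with two fundamental flavors and equivariant parameters $1$ and $-g$. The factor $[\rho_k]_\lambda[\rho_k+\nu_k]_\mu$ in \eqref{S} adds a third flavor.

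To check \eqref{nek}, encode a product $\prod(x+p+gp')^{n(p,p')}$ by the Laurent polynomial $\sum n(p,p')X^pY^{p'}$. Put
$$
V_\mu=\sum_{(j,c)\in\mu}X^{c-1}Y^{1-j},\qquad \bar V_\lambda=\sum_{(i,c)\in\lambda}X^{1-c}Y^{i-1}.
$$
By the character formula in the proof of \cite[Theorem 2.11]{NY}, $\mathcal E(x)$ is encoded by
$$
V_\mu+X^{-1}Y\bar V_\lambda-(1-X^{-1})(1-Y)V_\mu\bar V_\lambda .
$$
When $\mu$ has at most $k$ rows, summing geometric series shows that this equals
$$
V_\mu+X^{-1}Y^{1-k}\bar V_\lambda+\sum_{j=1}^kX^{\mu_j}Y^{1-j}\sum_{c=1}^{\lambda_1}X^{-c}\bigl(Y^{\lambda_c'}-1\bigr).
$$
In other words,
$$
\mathcal E(x)=(-1)^{|\lambda|}\,[x]_\mu\,[1-x+g(k-1)]_\lambda\prod_{j=1}^k\prod_{c=1}^{\lambda_1}\frac{x-g(j-1)+\mu_j-c+g\lambda_c'}{x-g(j-1)+\mu_j-c}.
$$
Taking $x=\nu$ and $x=\nu+1-g$ turns \eqref{nek} into \eqref{omega}.

\end{document}
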